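\documentclass[letterpaper,DIV=17]{scrartcl}
\usepackage{amssymb,amsthm,mathtools,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\OP}{O_{\Pp}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Annealing bottlenecks in the quantum Sherrington--Kirkpatrick glass}
\author{Claude}
\date{Autonomous unpublished manuscript}
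\maketitle

\begin{abstract}
We follow the ground state of the Sherrington--Kirkpatrick (SK) model, with Gaussian longitudinal fields of any positive variance, as a transverse field is lowered to zero. With probability tending to one, the spectral gap drops below $e^{-\sqrt N}$ on the way, and the number of such bottlenecks diverges with the number $N$ of spins. At each of them the local magnetizations jump macroscopically within a field interval of length at most $e^{-\sqrt N}$. Hence no annealing schedule of duration $e^{\sqrt N/2}$ tracks the ground state. In the presence of a random longitudinal field, this proves the existence of the glass-phase bottlenecks conjectured by Knysh. The proof is non-perturbative and does not use the Parisi formula. Its main ingredients are the existence of macroscopic excitations of bounded energy and a form of chaos in the transverse field.

\medskip\noindent
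{\small\textbf{Keywords:} quantum annealing, spin glass, spectral gap, tunnelling, chaos}
\end{abstract}

\tableofcontents

\section{Introduction to annealing in a transverse field}

Quantum annealing \cite{KN98,FGGS00,AL18} searches for the optimum of a classical energy by adding a transverse field and then removing it slowly. Its speed is limited by the smallest spectral gap met along the way. The standard mean-field test case is the SK glass \cite{SK75}. On $\mathcal H_N=\ell^2(\{-1,1\}^N)$ the Pauli matrices act by
\[
(S_j^z\phi)(\tau)=\tau_j\phi(\tau),\qquad (S_j^x\phi)(\tau)=\phi(\tau^j),
\]
where $\tau^j$ is the configuration $\tau$ with its $j$th spin flipped. The quantum SK Hamiltonian is
\begin{equation}\label{eq:H}
H_N(b)=-U-b\sum_{j=1}^NS_j^x,\qquad
U(\tau)=\frac1{\sqrt N}\sum_{j<k}g_{jk}\tau_j\tau_k+\sum_{j=1}^Nh_j\tau_j .
\end{equation}
Its data are:
\begin{enumerate}
\item independent standard Gaussian couplings $g_{jk}=g_{kj}$,
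\item longitudinal fields $\bh=(h_1,\dots,h_N)$, which are centered Gaussians of a fixed variance $h^2>0$, independent of each other and of the couplings, and
\item a transverse field $b>0$, which is the annealing parameter.
\end{enumerate}
By the Perron--Frobenius theorem there is a unique positive normalized ground state $\psi_b$. We write $-\Phi_b$ for its energy and $\Delta_N(b)$ for the gap above it. The longitudinal fields break the spin-flip symmetry, so a small gap cannot be attributed to a symmetric doublet.

The strong-field part of the annealing path was analyzed by Manai and Warzel \cite{MW26}. For $b>4$ their correlation inequality bounds the susceptibility $D^2_{\bh}\Phi_b$ by $(b-4)^{-1}+o(1)$, uniformly in $\bh$. Whether annealing is efficient depends on the other end of the path, deep in the glass phase. That end is the subject of this paper.

\subsection{Bottlenecks}

Our main result is that the ground state of a typical sample undergoes many abrupt macroscopic rearrangements at weak transverse field.

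\begin{theorem}[Bottlenecks]\label{thm:main}
Let $h,\alpha,p>0$ and $L\in\mathbb N$. There are $\gamma,c>0$ such that for all large $N$, with probability at least $1-p$, the range $[N^{-\alpha},N^{-\gamma}]$ contains $L$ disjoint intervals $[b_-,b_+]$ with the following properties.
\begin{enumerate}[(i)]
\item $b_+-b_-\le e^{-\sqrt N}$, and for all $b\in[b_-,b_+]$,
\[
\Delta_N(b)\le e^{-\sqrt N},\qquad \|D^2_{\bh}\Phi_b\|\ge e^{\sqrt N}.
\]
\item The ground states at the two ends are macroscopically different:
\[
\langle\psi_{b_-},\psi_{b_+}\rangle\le\frac2{\sqrt N},\qquad
\frac1N\sum_{j=1}^N\big|\langle S_j^z\rangle_{\psi_{b_+}}-\langle S_j^z\rangle_{\psi_{b_-}}\big|\ge c .
\]
\end{enumerate}
\end{theorem}

We complete the proof in Subsection~\ref{sub:final}. It relies on the next two theorems, which describe the states of nearly minimal energy.

\subsection{Low-lying valleys}

By a \emph{state} we mean a real unit vector $\phi\in\mathcal H_N$. Its \emph{excess} energy and its magnetization are
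\[
\cE_b(\phi)=\langle\phi,(H_N(b)+\Phi_b)\phi\rangle,\qquad \bm(\phi)=\big(\langle S_j^z\rangle_\phi\big)_{j\le N}.
\]
We measure vectors in the norm $|\bv|_N=\|\bv\|_2/\sqrt N$ and set
\[
\cM_K(b)=\{\bm(\phi):\ \phi\text{ is a state with }\cE_b(\phi)\le K\}.
\]
The threshold $K$ will not grow with $N$, although $\Phi_b$ is extensive.

\begin{theorem}[Macroscopic excitations of bounded energy]\label{thm:valleys}
For $h,p>0$ there are $K,\ell_0>0$ with the following property. If $b=b_N\to0$, then for all large $N$, with probability at least $1-p$, there are $\sigma,\sigma'\in\{-1,1\}^N$ which differ in at least $\ell_0N$ sites and both lie within distance $b^{1/8}$ of $\cM_K(b)$.
\end{theorem}

This is proved in Subsection~\ref{sub:valleys}. For the classical model, distant configurations whose energies are within $o(N)$ of the optimum are known from \cite{Cha09,CHL18}. We need an excess of order one.

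\subsection{Chaos in the transverse field}

The valleys at well-separated transverse fields extend in orthogonal directions.

\begin{theorem}[Chaos]\label{thm:chaos}
Let $\alpha_0=h^2/(300(1+h^2))$, $0<\alpha'\le\alpha_0$ and $\alpha\ge10\alpha'$. For every $K$, as $N\to\infty$,
\[
\sup\Big\{\tfrac1N\,|\bm\cdot(\bm'-\bm'')|:\ \bm\in\cM_K(N^{-\alpha}),\ \ \bm',\bm''\in\cM_K(N^{-\alpha'})\Big\}\longrightarrow0
\quad\text{in probability.}
\]
\end{theorem}

The proof occupies Subsection~\ref{sub:chaos}.

\section{Applications to quantum annealing}

\subsection{Minimal gap and adiabatic evolution}

Since $p$ is arbitrary in Theorem~\ref{thm:main}, we obtain the following.

\begin{corollary}[Minimal gap]\label{cor:gap}
For all $h,b_0>0$,
\[
\lim_{N\to\infty}\Pp\Big(\inf_{0<b\le b_0}\Delta_N(b)\le e^{-\sqrt N}\Big)=1 .
\]
\end{corollary}

A small gap only invalidates the usual sufficient condition for adiabaticity. The additional information in Theorem~\ref{thm:main} shows that adiabaticity does fail, even for schedules tailored to the sample.

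\begin{corollary}[Loss of the ground state]\label{cor:adiabatic}
Let $h,b_0,\eps>0$. With probability tending to one, the following holds for every $T\le e^{\sqrt N/2}$, every continuous schedule $b:[0,T]\to[0,\infty)$ with $b(0)\ge b_0$ and $b(T)=0$, and every normalized solution of $i\dot\Psi(t)=H_N(b(t))\Psi(t)$. There is a time $t$ with $b(t)>0$ and
\[
|\langle\psi_{b(t)},\Psi(t)\rangle|^2\le\tfrac12+\eps .
\]
\end{corollary}

\begin{proof}
Take one interval $[b_-,b_+]$ from Theorem~\ref{thm:main}. There are times $t_+<t_-$ with $b(t_\pm)=b_\pm$ between which the schedule stays in this interval. During that period $\|H_N(b(t))-H_N(b_+)\|\le Ne^{-\sqrt N}$. Hence $|\langle\psi_{b_+},\Psi(t)\rangle|$ changes by at most $TNe^{-\sqrt N}=o(1)$. Since $\psi_{b_+}$ and $\psi_{b_-}$ are asymptotically orthogonal,
\[
|\langle\psi_{b_+},\Psi(t_+)\rangle|^2+|\langle\psi_{b_-},\Psi(t_-)\rangle|^2\le1+o(1).\qedhere
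\]
\end{proof}

\subsection{Earlier work and scope}

Exponentially small gaps are well understood at first-order transitions. The main example is the quantum random energy model, for which the prediction of \cite{JKKM08} has rigorous counterparts in \cite{AW15,MW23}; see \cite{BFKSZ13} for a review. The SK transition is expected to be continuous, with a polynomially small gap at the critical point \cite{Kny16,BAGP26}. Any superpolynomial obstruction should therefore lie inside the glass phase.

Avoided crossings inside a glass phase were proposed as such an obstruction in \cite{SMTC02,AKR10}. The perturbative argument of \cite{AKR10} was disputed in \cite{KS10}. Knysh \cite{Kny16} then analyzed the Hopfield model with two Gaussian patterns. He found a cascade of bottlenecks with stretched-exponential gaps and conjectured the same phenomenon for the SK model. He also stressed that chaos alone does not imply it, since a chaotic ground state might still move continuously. Theorem~\ref{thm:main} excludes this possibility for every $h>0$. We know of no earlier proof of a superpolynomially small annealing gap in the SK model, other than one caused by the spin-flip symmetry.

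The results have the following limits.
\begin{itemize}
\item The case $h=0$, where one asks for the gap in the flip-symmetric sector, is not covered. The longitudinal fields are used in an essential way in Theorem~\ref{thm:chaos}.
\item We do not claim that the exponent $1/2$ is optimal, and we obtain no rate in Corollary~\ref{cor:gap}.
\item Corollary~\ref{cor:adiabatic} concerns adiabatic evolution. It does not exclude protocols that leave the ground state and return to it. Nor does it restrict approximate optimization, for which there are positive results at $h=0$ \cite{Mon19,OAI26}.
\end{itemize}

\section{Methods and proofs}

The proof of Theorem~\ref{thm:main} has three parts. First, if the ground state changes sides across a barrier of macroscopic width and height of order one, then it has to tunnel (Subsection~\ref{sub:barrier}). Second, at each scale of $b$ such a barrier can be created by a bounded tilt of $U$ along the valleys of Theorem~\ref{thm:valleys}, together with a small change of one field $h_i$ (Subsection~\ref{sub:create}). Third, by Theorem~\ref{thm:chaos} the tilts belonging to different scales are orthogonal Gaussian directions. The largest barrier height is a Lipschitz function of the disorder, so it cannot respond to all of them (Subsection~\ref{sub:insens}). The last two facts are compatible only if a barrier is present from the start.

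We use the notation of Section~1 with $U$ replaced by any potential $V:\{-1,1\}^N\to\mathbb R$, and write $\Phi_b(V)$ or $\cM_K(b;V)$ when needed. Always $b\le1$. For a set $A$ of configurations, $\cE_b[A]$ is the smallest excess of a state supported in $A$, with $\cE_b[\emptyset]=\infty$, and $\Phi_b[A]=\Phi_b-\cE_b[A]$. Adding a function $V$ to the potential changes every excess by at most $\osc V=\max V-\min V$. For $\bv\in[-1,1]^N$ we set $q_{\bv}(\tau)=\bv\cdot\tau/N$. The symbol $\OP$ denotes a bound in probability.

\subsection{Localization and Gaussian estimates}

We extend $\cE_b$ to a quadratic form on all real vectors. The first lemma is the discrete IMS localization formula, cf.\ \cite{CFKS87}.

\begin{lemma}[Localization]\label{lem:loc}
Let $\phi$ be a state and $A$ a set of configurations.
\begin{enumerate}[(a)]
\item If $\phi^2$ gives probability $w>0$ to a fixed pattern of $r$ spins, then the normalized restriction of $\phi$ to this pattern has excess at most $(\cE_b(\phi)+rb)/w$. Moreover, $\cE_b[A]\ge\min_\pm\cE_b[A\cap\{\tau_j=\pm1\}]-b$.
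\item Let $q$ take values in $[-1,1]$ and change by $O(1/N)$ under a spin flip. Fix finitely many intervals $I_r$ whose interiors cover $[-1,1]$. There are functions $f_r$ supported in $\{q\in I_r\}$ with $\sum_rf_r^2=1$ and $\sum_r\cE_b(f_r\phi)\le\cE_b(\phi)+O(1/N)$. In particular, $\cE_b[A]\ge\min_r\cE_b[A\cap\{q\in I_r\}]-O(1/N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Whenever $\sum_rf_r^2=1$,
\[
\sum_r\cE_b(f_r\phi)-\cE_b(\phi)=\frac b2\sum_{\tau,j}\phi(\tau)\phi(\tau^j)\sum_r\big(f_r(\tau)-f_r(\tau^j)\big)^2 .
\]
For (a) take the indicators of the patterns. For (b) take fixed Lipschitz functions of $q$.
\end{proof}

Call a random potential on at most $N$ spins \emph{admissible} if it has the form \eqref{eq:H} with independent Gaussian coefficients, where the $g_{jk}$ are centered with a common variance in $[1/4,4]$, and the $h_j$ have arbitrary means and a common variance of at least $h^2/4$. For a standard Gaussian vector $\bz=(z_{jk},z_j)$ let
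\begin{equation}\label{eq:W}
W_{\bz}(\tau)=\frac1N\sum_{j<k}z_{jk}\tau_j\tau_k+\frac1{\sqrt N}\sum_jz_j\tau_j .
\end{equation}
Note that $|W_{\bz}|\le2\|\bz\|_2$.

\begin{lemma}[Gaussian estimates]\label{lem:gauss}
Let $V$ be admissible, and let $W$ be an independent copy of $W_{\bz}$ or of its second sum alone. The following bounds hold uniformly in $N$ and $b$, with $C$ depending only on $h$.
\begin{enumerate}[(a)]
\item $\E|\Phi_b(V+uW)-\Phi_b(V)|\le C(|u|+u^2)$ for all $u\in\mathbb R$.
\item For each $u$ there is a random variable $R\ge0$ with $\E R\le Cu^2$ such that, for all states, each of the excesses for $V$ and for $V+uW$ is at most twice the other plus $R$.
\item For fixed $K,\delta>0$, the set $\cM_K(b;V)$ contains a $\delta$-net of cardinality $\OP(1)$.
\item The ground state satisfies $\E\big[1-\langle S_j^z\rangle^2\big]\le Cb$.
\item Call a pair of sites $i\ne j$ \emph{$t$-degenerate} if three of the four sets $\{\tau_i=\pm1,\tau_j=\pm1\}$ have excess at most $t$. This has probability at most $Ct^2$.
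\end{enumerate}
\end{lemma}

\begin{proof}
(a) The expectation $\E\Phi_b$ is $CN$-Lipschitz in the standard deviations of the $g_{jk}$ and of the $h_j$. Adding $uW$ increases their squares by at most $u^2/N$. Therefore
\begin{equation}\label{eq:sumrule}
0\le\E\big[\Phi_b(V+uW)-\Phi_b(V)\big]\le Cu^2 .
\end{equation}
The difference is also bounded below by $u\langle W\rangle$, evaluated in the ground state of $V$. This is a centered Gaussian of variance at most $2u^2$.

(b) Let $\Phi^{(r)}$ and $\cE^{(r)}$ refer to $V+ruW$. Since the Hamiltonian is affine in $r$,
\[
\cE^{(0)}+\cE^{(2)}=2\cE^{(1)}+\big(\Phi^{(0)}+\Phi^{(2)}-2\Phi^{(1)}\big).
\]
The bracket is non-negative by convexity, and \eqref{eq:sumrule} bounds its mean. The reverse comparison follows in the same way from $r=-1,0,1$.

(c) Take $W=\bz\cdot\tau/\sqrt N$. If $\cM_K$ contains $M$ points at mutual distance at least $\delta$, Sudakov's minoration \cite{LT91} gives
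\[
c\,\delta\sqrt{\log M}\le\E_{\bz}\sup_{\bm\in\cM_K}\frac{\bz\cdot\bm}{\sqrt N}\le K+\E_{\bz}\Phi_b(V+W)-\Phi_b(V).
\]
The right side is $\OP(1)$ by (a).

(d) The quantity $y=\Phi_b[\tau_j=1]-\Phi_b[\tau_j=-1]$ equals $2h_j$ plus a term independent of $h_j$, so it has a bounded density. If $y>0$, the eigenvalue equation restricted to $\{\tau_j=-1\}$ shows that this part of the ground state has norm at most $b/y$. The case $y<0$ is symmetric. Hence $1-\langle S_j^z\rangle^2\le4\min\{1,b^2/y^2\}$.

(e) We have $\Phi_b[\tau_i=s,\tau_j=s']=sh_i+s'h_j+c_{ss'}$, with $c_{ss'}$ independent of $(h_i,h_j)$. Among any three patterns, one differs from the other two in $\tau_i$ only and in $\tau_j$ only, respectively. The event thus confines $(h_i,h_j)$ to four squares of side $t$.
\end{proof}

Part (e) is a version of the isolation lemma \cite{MVV87} and of Minami's estimate \cite{Min96}.

\subsection{Proof of the existence of valleys}\label{sub:valleys}

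We use the cavity method \cite{MPV87} to show that a system with a single low-lying valley would have the replica-symmetric energy
\[
e_{\rm RS}=(1+h^2)\chi_0,\qquad \chi_0=\sqrt{\frac2{\pi(1+h^2)}} .
\]
This is ruled out in Appendix~\ref{app:RS}.

\begin{proof}[Proof of Theorem~\ref{thm:valleys}]
Call $\bm\in[-1,1]^N$ \emph{sharp} if $|\bm|_N^2\ge1-b^{1/4}$. Such a point lies within $b^{1/8}$ of a corner of the cube. Let $\mathcal R$ be the event that any two sharp points of $\cM_K(b)$ are within distance $\delta$. It suffices to find $K,\delta$ with $\Pp(\mathcal R)\le p$ for large $N$, since then $\ell_0=\delta^2/5$ will do. We will choose a small $\eta$, then a large $n$, then small $\eps$ and $\delta$, and finally $K$. None of them depends on $N$ or on the sequence $b_N$.

Remove the spins $a=1,\dots,n$. Put $\bw_a=(g_{aj})_{j>n}$ and $\bw_s=\sum_as_a\bw_a$ for $s\in\{-1,1\}^n$. Let $\Psi(\xi)$ and $\bm(\xi)$ be the value of $\Phi_b$ and the ground-state magnetization of the remaining system in an additional longitudinal field $\xi/\sqrt N$. Let $\Phi(r,r')$ be the value of $\Phi_b$ for the full system after multiplying the $\bw_a$ by $r$ and $h_1,\dots,h_n$ by $r'$. The transverse fields on the removed spins and their mutual couplings have norm $o(1)$. Therefore
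\begin{equation}\label{eq:cavity}
\Phi(r,r')=\max_s\Big\{r'\sum_{a\le n}h_as_a+\Psi(r\bw_s)\Big\}+o(1).
\end{equation}

\emph{Step 1: Perturbed ground states stay in the valley.}
Let $\zeta$ be an independent standard Gaussian vector. For $u\in\{n,(1-\eta)^2n\}$ set
\[
\xi_u=\sqrt u\,\zeta,\qquad \xi_u'=\xi_u-\gamma_u\sqrt N\,(h_j)_{j>n},\qquad \gamma_u=1-\sqrt{1-u/(Nh^2)} .
\]
The field $\xi_u'$ leaves the law of the remaining system unchanged. Consider the ground states for $\xi\in\{0,\xi_u,\xi_u'\}$, with the removed spins set to $+1$. Their magnetizations, like that of $\psi_b$, are sharp with probability tending to one by Lemma~\ref{lem:gauss}(d).

For fixed $n$, the excess of these states in the unperturbed remaining system is $\OP(1)$. This follows from Lemma~\ref{lem:gauss}(b) and the fact that the potentials for $\xi_u$ and $\xi_u'$ differ by $\OP(1)$. The states are independent of the $\bw_a$, so $\bw_a\cdot\bm(\xi)/\sqrt N=\OP(1)$. Also $\Phi_b=\Psi(0)+\OP(1)$ by \eqref{eq:cavity} and Lemma~\ref{lem:gauss}(a). Their excess in the full system is therefore $\OP(1)$.

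We choose $K$ so large that, outside an event of probability $\eps$, all these magnetizations are sharp points of $\cM_K(b)$. On $\mathcal R$ they are then within $\delta$ of each other and of $\bm(\psi_b)$.

\emph{Step 2: Linear response.}
Let $\Gamma_u=\E_\zeta\Psi(\xi_u)-\Psi(0)$ and $\Theta_u=\E_\zeta|\bm(\xi_u)-\bm(0)|_N^2$. Step 1 gives $\E[1_{\mathcal R}\Theta_u]\le\delta^2+4\eps$. Condition on the remaining system, and let $\xi$ be an independent Gaussian vector with covariance $u\cdot\mathrm{Id}$. Then
\[
\Psi(\xi)-\Psi(0)-\frac{\xi\cdot\bm(0)}{\sqrt N}-\Gamma_u
\]
is centered, and its variance is at most $u\Theta_u$ by the Gaussian Poincar\'e inequality. We choose $\eps$ and $\delta\le n^{-1/2}$ so small that on $\mathcal R$, outside an event of probability $p/8$, the conclusion of Step 1 holds and this quantity has modulus at most one for both $\xi=\xi_u$ and for all $\xi=r\bw_s$ with $r\in\{1,1-\eta\}$.

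From now on we work on $\mathcal R$ and discard further events of total probability $p/2$. The constants in $O(\sqrt n)$ depend only on $p$ and $h$. We may assume $|\bh|_N\le2h$.

\emph{Step 3: The value of $\Gamma_u$.}
Put $\chi=\bh\cdot\bm(\psi_b)/(Nh^2)$, so that $|\chi|\le2/h$. For standard Gaussian vectors $X,X'$ with correlation $1-\gamma_u$, the Hermite expansion gives $\E(f(X)-f(X'))^2\le2\gamma_u\E\|\nabla f\|_2^2$. Hence $\E(\Psi(\xi_u')-\Psi(0))^2\le2u$.

By convexity, $\Psi(\xi_u)-\Psi(\xi_u')$ lies between $\gamma_u\bh\cdot\bm(\xi_u')$ and $\gamma_u\bh\cdot\bm(\xi_u)$. By Step 1, both equal $u\chi/2+O(n\delta)$. Since also $\xi_u\cdot\bm(0)/\sqrt N=O(\sqrt n)$, Step 2 yields
\[
\Gamma_u=\tfrac12u\chi+O(\sqrt n).
\]

\emph{Step 4: The energy.}
Given the remaining system, the variables $x_a=\bw_a\cdot\bm(0)/\sqrt N$ are independent centered Gaussians of variance $1-o(1)$. For $r,r'\in\{1,1-\eta\}$, \eqref{eq:cavity} and Steps 2 and 3 give
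\begin{align*}
\Phi(r,r')-\Psi(0)&=\sum_{a\le n}|r'h_a+rx_a|+\tfrac12nr^2\chi+O(\sqrt n)\\
&=n\sqrt{\tfrac2\pi(r^2+r'^2h^2)}+\tfrac12nr^2\chi+O(\sqrt n).
\end{align*}
Let $e_i=N^{-1/2}\sum_{j\ne i}g_{ij}\langle S_i^zS_j^z\rangle_{\psi_b}$. The function $\Phi(r,r')$ is convex, so its derivatives at $(1,1)$ dominate the left difference quotients. With an error $\omega=C\eta+O(n^{-1/2}/\eta)$, this means
\[
\frac1n\sum_{a\le n}e_a\ge\chi_0+\chi-\omega,\qquad
\frac1n\sum_{a\le n}h_a\langle S_a^z\rangle_{\psi_b}\ge h^2\chi_0-\omega .
\]
The summands are exchangeable in the site index. They have bounded second moments, because $\sum_ie_i^2\le\|(g_{ij})\|^2$. Both averages thus differ from the corresponding averages over all $N$ sites by $O(n^{-1/2})$. The second inequality then says $\chi\ge\chi_0-C\omega$, and we obtain
\[
\frac1N\max U\ge\frac1N\langle U\rangle_{\psi_b}=\frac1{2N}\sum_{i=1}^Ne_i+h^2\chi\ge e_{\rm RS}-C\omega .
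\]
For small $\eta$ and large $n$, this has probability $o(1)$ by Lemma~\ref{lem:RS}. Hence $\Pp(\mathcal R)\le p$ for large $N$.
\end{proof}

\subsection{Proof of chaos}\label{sub:chaos}

The idea is to use spins in a very strong longitudinal field. At the smaller transverse field they are frozen, so their couplings to the other spins cannot be told apart from external fields. At the larger transverse field their quantum fluctuations reveal these couplings, which then act as fresh disorder.

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
Set $b=N^{-\alpha}$, $b'=N^{-\alpha'}$, $n=\lceil N^{9\alpha'}\rceil$ and $\Lambda^2=(16+8h^2)\log n$. Write $\bh=\bh'+\bh''$ with independent centered Gaussian vectors of variance $h^2/2$. For large $N$,
\[
\Pp(\Lambda\le h_a'\le2\Lambda)\ge e^{-2\Lambda^2/h^2}=n^{-16-32/h^2}.
\]
Since $\alpha'\le\alpha_0$, with probability tending to one at least $n$ sites satisfy $\Lambda\le h'_a\le2\Lambda$. We condition on $\bh'$ and let $G$ consist of the first $n$ of them. Define $\bw_a=(g_{aj})_{j\notin G}$, $\bw_s$ and $\Psi$ as in Subsection~\ref{sub:valleys}, with $G$ as the removed set.

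\emph{Step 1: At field $b$ the spins in $G$ are frozen.}
Since $nb\to0$ and $n^2/\sqrt N\to0$, we may drop the transverse fields on $G$ and the couplings within $G$, at a cost $o(1)$ in norm. The Hamiltonian then splits into sectors $s\in\{-1,1\}^G$ with energies $-P_s$, where $P_s=\sum_ah_as_a+\Psi(\bw_s)$.

Let $P_+$ refer to $s\equiv1$, and let $S$ be the set where $s_a=-1$. Then $P_+-P_s-2\sum_{a\in S}h_a'$ is an odd function of $(h_a'',\bw_a)_{a\in S}$. In standard Gaussian coordinates its squared Lipschitz constant is at most $(4+2h^2)|S|$. Gaussian concentration gives
\[
\Pp\big(P_+-P_s\le\Lambda|S|\big)\le n^{-2|S|}.
\]
Summing over $S\neq\emptyset$, we see that with probability tending to one all other sectors have excess at least $\Lambda\to\infty$.

Consequently a state of excess at most $K$ has weight $1-o(1)$ in the sector $s\equiv1$. Its normalized restriction has excess at most $K+1$ for the admissible system on $G^c$ with the fields
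\[
\tilde h_j=h_j+\frac1{\sqrt N}\sum_{a\in G}g_{aj}.
\]
Let $\mathcal F$ be generated by $\bh'$, $(g_{ij})_{i,j\notin G}$ and $(\tilde h_j)_{j\notin G}$. By Lemma~\ref{lem:gauss}(c), for every $\delta>0$ the set $\cM_K(b)$ is covered by $\OP(1)$ balls of radius $\delta$ with $\mathcal F$-measurable centers $\bu\in[-1,1]^N$ that vanish on $G$. It thus suffices to show, for one such $\bu$, that the oscillation of $\langle q_{\bu}\rangle_\phi$ over the states with $\cE_{b'}(\phi)\le K$ tends to zero in probability.

\emph{Step 2: Two free Gaussian directions.}
Let $A=n^{-1/2}\sum_{a\in G}(1-\tau_a)\in[0,2\sqrt n]$. The shift
\[
g_{aj}\mapsto g_{aj}-\frac{\theta u_j}{\sqrt{nN}},\qquad h_j''\mapsto h_j''+\frac{\theta\sqrt n\,u_j}N\qquad(a\in G,\ j\notin G)
\]
adds $\theta Aq_{\bu}$ to $U$. The shift $h_a''\mapsto h_a''-\theta/\sqrt n$ for $a\in G$ adds $\theta A$, up to a constant. Both leave the variables generating $\mathcal F$ unchanged, and both have length at most $C|\theta|$ in standard Gaussian coordinates.

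Let $V$ be $A$ or $Aq_{\bu}$. Conditionally on $\mathcal F$ and on the orthogonal coordinates, the coefficient of $V$ in $U$ has a density bounded by $C$. The function $\theta\mapsto\Phi_{b'}(U+\theta V)$ is convex with slope at most $2\sqrt n$ in modulus. Its second difference with step $r$ therefore has Lebesgue integral at most $4\sqrt n\,r^2$, and so
\[
\E\big[\Phi_{b'}(U+rV)+\Phi_{b'}(U-rV)-2\Phi_{b'}(U)\big]\le C\sqrt n\,r^2 .
\]
If $\phi,\phi'$ have excess at most $K'$, then $r(\langle V\rangle_\phi-\langle V\rangle_{\phi'})$ is at most $2K'$ plus this second difference. We take $r=n^{-1/4}$. For every fixed $K'$, uniformly over the states of excess at most $K'$,
\begin{equation}\label{eq:osc}
\langle A\rangle_\phi=\langle A\rangle_{\psi_{b'}}+\OP(n^{1/4}),\qquad
\langle Aq_{\bu}\rangle_\phi=\langle Aq_{\bu}\rangle_{\psi_{b'}}+\OP(n^{1/4}).
\end{equation}

\emph{Step 3: At field $b'$ the spins in $G$ fluctuate.}
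Fix $a\in G$, and let $p_a$ be the probability of $\tau_a=-1$ under $\psi_{b'}^2$. Put $\Phi_*=\max_\pm\Phi_{b'}[\tau_a=\pm1]$. Then
\[
\Phi_{b'}\le\Phi_*+b'\langle S_a^x\rangle_{\psi_{b'}}\le\Phi_*+2b'\sqrt{p_a}.
\]
Let $R_a$ be the larger modulus of the mean local field $h_a+N^{-1/2}\sum_{j\ne a}g_{aj}\langle S_j^z\rangle$ in the ground states of the two sectors $\tau_a=\pm1$. Take the ground state of the better sector and rotate the spin $a$ by the optimal angle. This trial state gives
\[
\Phi_{b'}\ge\Phi_*+\sqrt{R_a^2+b'^2}-R_a\ge\Phi_*+\frac{b'^2}{2R_a+1}.
\]
Hence $p_a\ge b'^2/(4R_a+2)^2$.

To bound $R_a$, let $\Psi$ and $\bm$ now refer to the system without the single spin $a$, and let $\xi=\pm(g_{aj})_{j\ne a}$. By convexity,
\[
\Psi(\xi)-\Psi(0)\le\frac{\xi\cdot\bm(\xi)}{\sqrt N}\le\Psi(2\xi)-\Psi(\xi).
\]
Lemma~\ref{lem:gauss}(a) then yields $\E R_a\le C\Lambda$. By Jensen's inequality,
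\begin{equation}\label{eq:Alarge}
\langle A\rangle_{\psi_{b'}}=\frac2{\sqrt n}\sum_{a\in G}p_a\ge\frac{\sqrt n\,b'^2}{\OP(\Lambda^2)}\gg n^{1/4},
\end{equation}
because $n^{1/4}b'^2\ge N^{\alpha'/4}$.

\emph{Step 4: Conclusion.}
Put $\bar q=\langle Aq_{\bu}\rangle_{\psi_{b'}}/\langle A\rangle_{\psi_{b'}}$. Suppose a state $\phi$ of excess at most $K'$ is supported in $\{|q_{\bu}-x|\le\delta\}$. Since $A\ge0$, we have $|\langle Aq_{\bu}\rangle_\phi-x\langle A\rangle_\phi|\le\delta\langle A\rangle_\phi$. Thus $|x-\bar q|\le\delta+o(1)$ by \eqref{eq:osc} and \eqref{eq:Alarge}.

Lemma~\ref{lem:loc}(b) splits any state of excess at most $K$ into pieces with such supports. The pieces whose normalized excess exceeds $K'=(K+1)/\delta$ have total weight at most $\delta$. Therefore $|\langle q_{\bu}\rangle_\phi-\bar q|\le4\delta+o(1)$ for all such states. Since $\delta$ is arbitrary, the proof is complete.
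\end{proof}

\subsection{Barriers and tunnelling}\label{sub:barrier}

Fix $\rho>0$ and an interval $I$ of transverse fields. The \emph{barrier height} of a potential $V$ is
\begin{equation}\label{eq:F}
F(V)=\sup\ \min\Big\{\cE_b[q_{\bv}\le x+\rho],\ \ \cE_{b'}[q_{\bv}\ge x],\ \ \min_{b\le b''\le b'}\cE_{b''}[x\le q_{\bv}\le x+\rho]\Big\}.
\end{equation}
The excesses refer to $V$, and the supremum runs over $\bv\in[-1,1]^N$, $x\in\mathbb R$ and $b<b'$ in $I$. So $F(V)$ is large if the ground state changes sides across a slab that stays energetically unfavorable throughout. From the definition,
\begin{equation}\label{eq:FLip}
|F(V)-F(V')|\le\osc(V-V').
\end{equation}

\begin{proposition}[Tunnelling]\label{prop:tunnel}
Let $\rho,\eps,\gamma>0$ and $I\subset[N^{-1/2},N^{-\gamma}]$. For large $N$ and outside an event of probability $O(1/N)$, the inequality $F(U)>\eps$ implies that $I$ contains an interval with the properties (i) and (ii) of Theorem~\ref{thm:main}, with $c=\rho/4$.
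\end{proposition}

\begin{proof}
Choose $\bv$, $x$ and a field interval for which the minimum in \eqref{eq:F} exceeds $\eps$. Write $q=q_{\bv}$, and let $\pi_b$ be the law of $q$ under $\psi_b^2$. For any function $f$,
\begin{equation}\label{eq:Dirichlet}
\cE_b(f\psi_b)=\frac b2\sum_{\tau,j}\psi_b(\tau)\psi_b(\tau^j)\big(f(\tau)-f(\tau^j)\big)^2 .
\end{equation}

We start with an Agmon-type estimate \cite{Agm82}. Suppose $\cE_b[q\in B]\ge\eps$ for an interval or half-line $B$. Let $\delta^2=2eb/(\eps N)$, so that $\delta\ge2/N$, and let $B_r$ be the set of points at distance at least $r\delta$ from $B^c$. Apply \eqref{eq:Dirichlet} to the piecewise linear function of $q$ that vanishes off $B_r$ and equals one on $B_{r+1}$. For $r\ge2$ this gives
\[
\eps\,\pi_b(B_{r+1})\le\frac{2b}{N\delta^2}\,\pi_b(B_{r-1})=\frac\eps e\,\pi_b(B_{r-1}).
\]
By iteration, the points at distance at least $\rho/3$ from $B^c$ carry mass at most $\eta:=\exp(-c_1N^{(1+\gamma)/2})$, where $c_1=c_1(\rho,\eps)>0$.

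Let $f$ be the function of $q$ that rises linearly from $0$ at $x+0.4\rho$ to $1$ at $x+0.6\rho$. Throughout the chosen field interval, the middle third of $[x,x+\rho]$ has mass at most $\eta$. Hence $\cE_b(f\psi_b)\le\eta$ by \eqref{eq:Dirichlet}. The mean $\langle f\rangle_{\psi_b}$ is continuous in $b$, and it goes from at least $1-\eta$ to at most $\eta$. So there is a subinterval $[b_-,b_+]$ on which it passes from $1-1/N$ to $1/N$ and stays between these values.

Writing $1=f+(1-f)$ gives $\langle\psi_{b_-},\psi_{b_+}\rangle\le2/\sqrt N$. The means of $q$ at $b_-$ and $b_+$ differ by at least $\rho/4$. This proves (ii).

For $b\in[b_-,b_+]$, under the measure $\psi_b^2$,
\[
\operatorname{Var}(f)\ge\frac1{3N},\qquad \operatorname{Cov}(q,f)\ge\frac\rho{9N}.
\]
The second bound holds because $f$ is a non-decreasing function of $q$, and the two sides of the middle third have masses whose product is at least $1/(3N)$. The min--max principle gives $\Delta_N(b)\le3N\eta$. Second-order perturbation theory and the Cauchy--Schwarz inequality give
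\[
\frac1N\|D^2_{\bh}\Phi_b\|\ge\frac{d^2}{d\theta^2}\Phi_b(U+\theta q)\Big|_{\theta=0}\ge\frac{2\operatorname{Cov}(q,f)^2}{\cE_b(f\psi_b)}\ge\frac{\rho^2}{41N^2\eta}.
\]
Finally, $D^2_{\bh}\Phi_b\ge0$, and Gaussian integration by parts shows $\E\tr D^2_{\bh}\Phi_b\le N/h$. Thus $\int_0^1\|D^2_{\bh}\Phi_b\|\,db\le N^2$ outside an event of probability $O(1/N)$. This forces $b_+-b_-\le41N^3\eta/\rho^2$ and proves (i).
\end{proof}

\subsection{Creating a barrier}\label{sub:create}

Let $0<\alpha\le\alpha_0$ and $\nu\in\mathbb N$. From now on we use the scales and the interval
\[
b_k=N^{-\alpha10^{-k}}\quad(k=1,\dots,\nu+1),\qquad I=[b_1,b_{\nu+1}].
\]
We realize the disorder as
\[
U=\bar U+W_{\bz},
\]
where $\bar U$ is admissible and independent of $\bz$. Its couplings $g_{jk}$ have variance $1-1/N$, and its fields have variance $h^2-1/N$. By Lemma~\ref{lem:gauss}(b), each of the sets $\cM_K(b_k;U)$ and $\cM_K(b_k;\bar U)$ is contained in the other one taken at a threshold $\OP(1)$.

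A \emph{tilt} is a function $\lambda q_{\bv}^2+\mu q_{\bv}$ with $\bv\in[-1,1]^N$. Up to a constant it equals $W_{\by}$, where $y_{ij}=2\lambda v_iv_j/N$ and $y_j=\mu v_j/\sqrt N$. These vectors satisfy
\begin{equation}\label{eq:gram}
\|\by\|_2^2\le2\lambda^2+\mu^2,\qquad
\by\cdot\by'=2\lambda\lambda'\Big[\Big(\frac{\bv\cdot\bv'}N\Big)^2+O\Big(\frac1N\Big)\Big]+\mu\mu'\,\frac{\bv\cdot\bv'}N .
\end{equation}
Let $\mathcal T_k(K;V)$ be the set of tilts with $|\lambda|,|\mu|\le K$ whose direction $\bv$ lies within $b_k^{1/8}$ of $(\bm-\bm')/2$ for some $\bm,\bm'\in\cM_K(b_k;V)$.

\begin{proposition}[Creation of a barrier]\label{prop:create}
For $p>0$ there are $K,\rho,\kappa>0$ and $t_*\in(0,1]$, depending only on $p$ and $h$, with the following property. Let $k\le\nu$ and $0<t\le t_*$. For large $N$, with probability at least $1-p/2$, there are at least $\kappa N$ sites $i$ for which one can find $u\in\{0,\pm t\}$ and $V\in\mathcal T_k(K;U+u\tau_i)$ with
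\[
F(U+u\tau_i+V)\ge10^{-5}t .
\]
\end{proposition}

\begin{proof}
We set $\ell=10^{-3}$ and $d=\ell^2t$, so the goal is a barrier of height $10d$.

\emph{Step 1: Two balanced valleys.}
There are $K_0,\ell_0$ and $\bar U$-measurable configurations $\sigma,\sigma'$, differing on a set $D$ with $|D|\ge\ell_0N$, such that with probability at least $1-p/4$ both lie within $b_k^{1/8}$ of $\cM_{K_0}(b_k;U)$. Indeed, transfer Theorem~\ref{thm:valleys} to $\bar U$, choose the first suitable pair in some fixed order (or a fixed pair if there is none), and transfer back to $U$. We work on this event and set $\rho=\ell\ell_0$. Put
\[
\bv=\frac{\sigma-\sigma'}2,\qquad \epsilon_j=v_j\tau_j\quad(j\in D),\qquad q=\frac1{|D|}\sum_{j\in D}\epsilon_j=\frac N{|D|}\,q_{\bv}.
\]
For $|\mu|\le K_0+3$ consider
\[
U_\mu=U+\lambda(q^2-1)+\mu q,\qquad \lambda=2\ell^{-2}(K_0+2).
\]
In Steps 1 and 2 the transverse field is $b_k$. The states associated with $\sigma$ and $\sigma'$ have $\langle q\rangle=\pm1+o(1)$. Hence $\Phi(U_\mu)\ge\Phi(U)-K_0+|\mu|-o(1)$. On the set $\{|q|\le1-\ell^2/2\}$ we have $U_\mu-U\le|\mu|-K_0-2$. For the potential $U_\mu$ we conclude
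\begin{equation}\label{eq:mid}
\cE_{b_k}\big[|q|\le1-\ell^2/2\big]\ge1 .
\end{equation}
By Lemma~\ref{lem:loc}(b), one of the two sets $C_\pm=\{\pm q\ge1-\ell^2\}$ has excess $o(1)$. For $\mu=\pm(K_0+2)$ the set $C_\mp$ has excess at least one, since $U_\mu\le U$ on it. The $2$-Lipschitz function $\mu\mapsto\Phi[C_+]-\Phi[C_-]$ therefore has a zero $\mu_*$ with $|\mu_*|\le K_0+2$. For $|\mu-\mu_*|\le d$,
\begin{equation}\label{eq:cores}
\cE_{b_k}[C_\pm]\le3d .
\end{equation}

\emph{Step 2: Few degenerate pairs.}
Let $\mathcal Y$ be the set of potentials with more than $\ell\ell_0^2N^2/100$ ordered $17t$-degenerate pairs. By Lemma~\ref{lem:gauss}(e), $\Pp(U\in\mathcal Y)\le Ct^2$. Here and in the rest of this step, $C$ may depend on $K_0$ and $\ell_0$.

For fixed $\mu$, passing from $U$ to $U_\mu$ shifts $\bz$ by a bounded $\bar U$-measurable vector. The corresponding Gaussian density ratio is bounded in $L^4$, so H\"older's inequality gives $\Pp(U_\mu\in\mathcal Y)\le Ct^{3/2}$. The set of $\mu$ with $U_\mu\in\mathcal Y$ thus has Lebesgue measure less than $d$, except with probability $C\sqrt t$. We choose $t_*$ so that this is at most $p/8$. We can then fix $\mu$ with $|\mu-\mu_*|\le d$ and $U_\mu\notin\mathcal Y$. Unless stated otherwise, excesses and $\Phi_b$ now refer to this $U_\mu$.

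\emph{Step 3: A stopping field.}
Let
\[
B_\pm=\{\pm q\ge1-2\ell\},\qquad \Sigma_\pm=\{1-2\ell\le\pm q\le1-\ell\}.
\]
By \eqref{eq:mid} and \eqref{eq:cores}, the inequalities
\begin{equation}\label{eq:stop}
\cE_b[B_\pm]\le30d\le\cE_b[\Sigma_\pm]
\end{equation}
are strict at $b=b_k$. Let $T>b_k$ be the first field at which one of them is an equality.

With probability tending to one, $T\le b_{k+1}$. Otherwise $B_+$ and $B_-$ would support states at field $b_{k+1}$ whose excess for $U$ is bounded by a constant and whose means of $q_{\bv}$ differ by at least $\ell_0$. This contradicts Theorem~\ref{thm:chaos}.

The inequalities \eqref{eq:stop} hold on $[b_k,T]$. After replacing $(\bv,\mu)$ by $(-\bv,-\mu)$ if necessary, we are in one of the following two cases.

\emph{Case 1: $\cE_T[B_+]=30d$.}
Add $10d\,q$ to $U_\mu$. This changes excesses by at most $20d$. Afterwards $\Sigma_+$ has excess at least $10d$ on $[b_k,T]$, and $B_+$ has excess at least $10d$ at $T$.

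At $b_k$, the value of $\Phi$ increases by at least $6d$, by \eqref{eq:cores}, while $\Phi[C_-]$ decreases by at least $9d$. Together with \eqref{eq:mid} and Lemma~\ref{lem:loc}(b), this shows that $\{q\le1-\ell\}$ has excess at least $10d$ at $b_k$. In terms of $q_{\bv}$, the slab $\Sigma_+$ has width at least $\rho$. Hence $F\ge10d$, and the claim holds for every site $i$ with $u=0$.

\emph{Case 2: $\cE_T[\Sigma_+]=30d$.}
In this case a positive fraction of the spins in $D$ can be flipped cheaply at field $T$. We first find many of them that cannot be flipped cheaply at field $b_k$.

In the minimizing state on $\Sigma_+$, the average over $i\in D$ of the probability of $\epsilon_i=-1$ is at least $\ell/2$. So this probability is at least $\ell/4$ for at least $\ell|D|/4$ sites. By Lemma~\ref{lem:loc}(a), these sites satisfy
\begin{equation}\label{eq:flipT}
\cE_T\big[\Sigma_+\cap\{\epsilon_i=-1\}\big]\le\frac{4(30d+T)}\ell\le\frac t8 .
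\end{equation}

Call $j\in D$ \emph{regular} if, for both signs, the minimizing state on $C_\pm$ at field $b_k$ gives probability at most $1/4$ to $\epsilon_j=\mp1$. At most $4\ell^2|D|$ sites are not regular. Let $i\ne j$ be regular. By \eqref{eq:cores} and Lemma~\ref{lem:loc}(a), the patterns $(\epsilon_i,\epsilon_j)=(+,+)$ and $(-,-)$ have excess at most $7d$ at field $b_k$, and
\begin{equation}\label{eq:regular}
\cE_{b_k}\big[C_-\cap\{\epsilon_i=-1\}\big]\le7d .
\end{equation}

Call $i\in D$ \emph{soft} if $\cE_{b_k}[q\ge-1/2,\ \epsilon_i=-1]\le2t$. In the corresponding minimizing state, the average over $j\in D$ of the probability of $\epsilon_j=1$ is at least $1/4$. So this probability is at least $1/8$ for at least $|D|/7$ sites $j$, of which at least $|D|/8$ are regular. For those $j$, the pattern $(-,+)$ has excess at most $8(2t+b_k)\le17t$.

Every regular soft site $i$ therefore belongs to at least $|D|/8$ ordered $17t$-degenerate pairs $(i,j)$. Since $U_\mu\notin\mathcal Y$, there are at most $0.08\,\ell|D|$ regular soft sites. This leaves at least $\ell|D|/8$ sites which satisfy \eqref{eq:flipT}, are regular, and are not soft. Fix such a site $i$, and add to $U_\mu$ the function
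\[
Y=t\big(10(q^2-1)+\tfrac12q-\epsilon_i\big).
\]
Let $\tilde\Phi_b$ refer to $U_\mu+Y$. We check the three terms in \eqref{eq:F}.
\begin{itemize}
\item Let $b\in[b_k,T]$. On $B_+$ we have $Y\ge-(\frac12+41\ell)t$, so $\tilde\Phi_b\ge\Phi_b-t$ by \eqref{eq:stop}. On $\{|q|\le1/2\}$ we have $Y\le-6t$. This slab thus has new excess at least $5t$.
\item At field $T$, we have $Y\ge(\frac32-41\ell)t$ on the set in \eqref{eq:flipT}, so $\tilde\Phi_T\ge\Phi_T+1.3\,t$. On $\{q\le1/2\}$ we have $Y\le t/2$. This half-space thus has new excess at least $0.8\,t$.
\item At field $b_k$, we have $Y\ge(\frac12-20\ell^2)t$ on the set in \eqref{eq:regular}, so $\tilde\Phi_{b_k}\ge\Phi_{b_k}+0.4\,t$. On $\{q\ge-1/2,\ \epsilon_i=1\}$ we have $Y\le-t/2$. On $\{q\ge-1/2,\ \epsilon_i=-1\}$ we have $Y\le3t/2$, but the old excess exceeds $2t$ because $i$ is not soft. By Lemma~\ref{lem:loc}(a), the half-space $\{q\ge-1/2\}$ thus has new excess at least $0.8\,t$.
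\end{itemize}
Using the direction $-\bv$ in \eqref{eq:F}, we obtain $F(U_\mu+Y)\ge0.8\,t$. This is the claim with $u=-tv_i$ and $\kappa=\ell\ell_0/8$.

In both cases the total tilt has direction $\bv$, and its coefficients are bounded in terms of $K_0$ and $\ell_0$. Since $\cM_{K_0}(b_k;U)\subset\cM_{K_0+2}(b_k;U+u\tau_i)$, it lies in $\mathcal T_k(K;U+u\tau_i)$ for a suitable $K$.
\end{proof}

\subsection{Insensitivity at most scales}\label{sub:insens}

\begin{proposition}[Insensitivity]\label{prop:insens}
Let $K,\eps,p'>0$, and let $\mathcal A_k$ be the set of potentials $V$ such that $F(V+V')\ge F(V)+\eps$ for some $V'\in\mathcal T_k(K;V)$. There is $\nu$ such that for all large $N$ some $k\le\nu$ satisfies $\Pp(U\in\mathcal A_k)\le p'$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:gauss}(b) and (c), there are $K'$ and $M$, independent of $\nu$, and for each $k$ there are $\bar U$-measurable tilts $V_{k,1},\dots,V_{k,M}$ with two properties.
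\begin{itemize}
\item Their coefficients are bounded by $K$, and their directions are half-differences of points of $\cM_{K'}(b_k;\bar U)$.
\item With probability at least $1-p'/2$, every tilt in $\mathcal T_k(K;U)$ is within $\eps/4$ of one of them in the supremum norm.
\end{itemize}
To obtain them, combine a fine net of $\cM_{K'}(b_k;\bar U)$ with a grid for $(\lambda,\mu)$, and use $|q_{\bv}-q_{\bv'}|\le|\bv-\bv'|_N$. If the net is too large, set all $V_{k,r}=0$.

Let $\by_{k,r}$ be the corresponding shifts of $\bz$. Theorem~\ref{thm:chaos} carries over to $\bar U$ by Lemma~\ref{lem:gauss}(b). With \eqref{eq:gram}, it shows that $\by_{j,r}\cdot\by_{k,r}\to0$ in probability for $j\ne k$. So with probability tending to one, for each $r$ the Gram matrix of $(\by_{k,r})_{k\le\nu}$ has norm at most $3K^2+1$.

Condition on such a $\bar U$. By \eqref{eq:FLip}, the function $f(\bz)=F(\bar U+W_{\bz})$ is $4$-Lipschitz. Hence
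\begin{equation}\label{eq:Bessel}
\sum_{k\le\nu}\E_{\bz}\,(\by_{k,r}\cdot\nabla f)^2\le16(3K^2+1).
\end{equation}
For a fixed vector $\by$, a Gaussian change of measure and the Cauchy--Schwarz inequality give
\[
\Pp_{\bz}\Big(f(\bz+\by)-f(\bz)\ge\frac\eps2\Big)\le\frac2\eps\int_0^1\E_{\bz}|\by\cdot\nabla f(\bz+s\by)|\,ds
\le\frac2\eps\,e^{\|\by\|_2^2/2}\big(\E_{\bz}(\by\cdot\nabla f)^2\big)^{1/2}.
\]
If $U\in\mathcal A_k$ and the approximation property holds, then \eqref{eq:FLip} shows that the event on the left occurs for some $\by=\by_{k,r}$. Summing over $r$, averaging over $k$ and using \eqref{eq:Bessel}, we find
\[
\frac1\nu\sum_{k\le\nu}\Pp(U\in\mathcal A_k)\le\frac{p'}2+\frac{C(K,\eps)M}{\sqrt\nu}+o(1).
\]
For large $\nu$ the right side is at most $p'$.
\end{proof}

\subsection{Proof of the main theorem}\label{sub:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\alpha\le\alpha_0$. Given $p$, take $K,\rho,\kappa,t_*$ from Proposition~\ref{prop:create}. Choose $p'>0$ so small that
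\begin{equation}\label{eq:choice}
3e^{1/(2h^2)}\sqrt{2p'}<\kappa p/2 .
\end{equation}
Let $j_0=\lceil1/p'\rceil$, and put
\[
t_j=10^{-6j}t_*\quad(1\le j\le j_0),\qquad \eps=5\cdot10^{-6}\,t_{j_0}.
\]
Take $\nu$ from Proposition~\ref{prop:insens} for these $K,\eps,p'$. This fixes $I$ and $F$. We claim that for large $N$,
\begin{equation}\label{eq:claim}
\Pp\big(F(U)\ge\eps\big)\ge1-p .
\end{equation}

Pick $k$ with $\Pp(U\in\mathcal A_k)\le p'$. The intervals $[5\cdot10^{-6}t_j,\,3t_j]$ are disjoint. So for some $t=t_j$ the set
\[
\mathcal B=\{V:\ 5\cdot10^{-6}t\le F(V)\le3t\}
\]
satisfies $\Pp(U\in\mathcal B)\le p'$.

Suppose \eqref{eq:claim} fails. Then, with probability at least $p/2$, we have $F(U)<\eps$ and the conclusion of Proposition~\ref{prop:create} holds for this $k$ and $t$. Let $i$ and $u$ be as in that proposition, and put $U'=U+u\tau_i$. By \eqref{eq:FLip}, $F(U')\le3t$. Either $U'\in\mathcal B$, or $F(U')<5\cdot10^{-6}t$. In the second case the tilt raises $F$ by at least $5\cdot10^{-6}t\ge\eps$, so $U'\in\mathcal A_k$.

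For fixed $i$ and $|u|\le1$, the law of $U+u\tau_i$ has a density with respect to that of $U$ whose $L^2$-norm is at most $e^{1/(2h^2)}$. Therefore
\[
\frac{\kappa p}2\le\sum_{u\in\{0,\pm t\}}\frac1N\sum_{i=1}^N\Pp\big(U+u\tau_i\in\mathcal A_k\cup\mathcal B\big)\le3e^{1/(2h^2)}\sqrt{2p'} .
\]
This contradicts \eqref{eq:choice} and proves \eqref{eq:claim}.

By Proposition~\ref{prop:tunnel}, with probability at least $1-p-o(1)$ the range $[N^{-\alpha/10},N^{-\alpha10^{-\nu-1}}]$ contains an interval with the properties (i) and (ii). To obtain $L$ disjoint intervals, apply this statement $L$ times with $p/(2L)$ in place of $p$, each time replacing $\alpha$ by $\alpha10^{-\nu-1}$.
\end{proof}

\appendix
\section{The replica-symmetric energy is not attained}\label{app:RS}

The next lemma restates the observation of \cite{SK75} that the replica-symmetric solution has negative entropy at low temperature.

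\begin{lemma}\label{lem:RS}
There is $c=c(h)>0$ such that $\Pp\big(\max U\le N(e_{\rm RS}-c)\big)\to1$.
\end{lemma}

\begin{proof}
Guerra's replica-symmetric bound \cite[Thm.~1.3.7]{Tal11} states that for $\beta>0$, $q\in[0,1]$ and a standard Gaussian $z$,
\[
\limsup_{N\to\infty}\frac1N\E\log\sum_\tau e^{\beta U(\tau)}\le\E\log2\cosh\big(\beta\sqrt{q+h^2}\,z\big)+\frac{\beta^2}4(1-q)^2 .
\]
Take $q=1-\chi_0/\beta$. We use $\log2\cosh y\le|y|+e^{-2|y|}$ and, by concavity of the square root,
\[
\sqrt{q+h^2}\;\E|z|\le e_{\rm RS}-\tfrac12\chi_0(1-q).
\]
This yields
\[
\limsup_{N\to\infty}\frac1N\E\max U\le e_{\rm RS}-\frac{\chi_0^2}{4\beta}+O(\beta^{-2}),
\]
which is less than $e_{\rm RS}$ for large $\beta$. The claim follows from Gaussian concentration of $\max U$.
\end{proof}

\end{document}
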